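\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\ZZ}{{\mathcal Z}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\z}{{\mathfrak z}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CT}{CT}

\newtheorem{thm}{Theorem}[section]
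\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title[Riemann-Roch for good quotients]{Riemann-Roch for good quotients and good moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Riemann-Roch theorem for good quotients by complex reductive groups, with no restriction on stabilizers or singularities. It computes the Baum-Fulton-MacPherson class of the invariants of any equivariant coherent sheaf as a finite sum of contour integrals of cycles on fixed loci.

We deduce that equivariant Chow groups have a canonical pushforward to the quotient, with distributions as coefficients. With this pushforward, the formula of Edidin and Graham for proper actions holds for all good quotients. A degeneration argument then gives a Riemann-Roch formula for smooth Artin stacks with good moduli spaces, whether or not they are quotient stacks.
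\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Riemann-Roch theorem of Baum, Fulton and MacPherson provides, for an algebraic space $Y$, an isomorphism $\tau_Y\colon G_0(Y)\to CH_*(Y)$ which commutes with proper pushforward \cite{Ful}. (All coefficients are complex.) Suppose that $Y$ is the quotient of a space $X$ by a group $G$. A class $\alpha$ in the equivariant Grothendieck group $G_0(G,X)$ then has a class of invariants $\alpha^G\in G_0(Y)$. The Riemann-Roch problem for quotients is to express $\tau_Y(\alpha^G)$ in terms of equivariant cycles on $X$ and its fixed loci.

For proper actions the problem was solved in work of Kawasaki \cite{Kaw}, Toen \cite{Toe}, and Edidin and Graham \cite{EG3,EG4}. When $X$ is smooth, the formula of \cite{EG3} reads
\begin{equation}\label{eqn.proper}
\tau_Y(\alpha^G)=\sum_{h}\phi\bigl(\tau^Z(\alpha^{[h]})\bigr),\qquad
\alpha^{[h]}=\left(\frac{\lambda_{-1}((\g/\z)^*)\,\iota^*\alpha}{\lambda_{-1}(N_\iota^*)}\right)(h).
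\end{equation}
The sum runs over the finitely many conjugacy classes having a fixed point. Here $Z$ is the centralizer of $h$, the map $\iota$ is the inclusion of $X^h$, the symbol $(h)$ denotes twisting by $h$, and $\tau^Z$ is the equivariant Riemann-Roch map. Finally, $\phi$ is the pushforward from equivariant Chow groups to $CH_*(Y)$.

A geometric invariant theory quotient with strictly semistable points is not of this kind, and for it \eqref{eqn.proper} breaks down twice. The conjugacy classes with fixed points form continuous families, and the map $\phi$ does not exist. Edidin, Geraschenko and Satriano \cite{EGS} raised the question of a Hirzebruch-Riemann-Roch theorem for Artin stacks with proper good moduli spaces. They also showed that these stacks admit no degree map on $0$-cycles which is nonzero on ordinary points and compatible with closed immersions.

In this paper we solve the Riemann-Roch problem for all good quotients. One may assume that $G$ is connected and reductive. Let $T$ be a maximal torus. The roots and the weights of the action cut $T$ into finitely many {\it layers} $C$, each a translate of a subtorus. A generic dominant weight $v$ determines a compact contour $C_v\subset C$. It also determines a map $\phi_C$ from the equivariant Chow groups of $X^C$ to $CH_*(Y)$, which is the pushforward from a Deligne-Mumford quotient. If $X$ is a smooth scheme and $\E$ is an equivariant vector bundle, our main result (Theorem \ref{thm.rr}) states that
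\begin{equation}\label{eqn.main}
\tau_Y(\E^G)=\sum_C\phi_C\left(\frac{\Td(T_{X^C})}{\Td(\n_C)}\int_{C_v}
\frac{\ch_t(\E)\,\ch_t\lambda_{-1}((\n/\n_C)^*)}{\ch_t\lambda_{-1}(N_C^*)}\,dt\right).
\end{equation}
Here $\n$ is the sum of the positive root spaces, $\n_C$ is the part fixed by $C$, $N_C$ is the normal bundle of $X^C$, and $\ch_t$ is the Chern character twisted by $t$. The theorem itself holds for every equivariant coherent sheaf, and $X$ may be singular or nonreduced and need not have a stable point. For a proper action only the layers which are points contribute. When $X$ is a point only the layer $T$ contributes, and \eqref{eqn.main} is the Weyl integration formula.

The individual terms of \eqref{eqn.main} depend on $v$. Our second result (Theorem \ref{thm.canonical}) is free of this choice. Let $K\subset G$ be a maximal compact subgroup. We show that the function $V\mapsto\tau_Y((V\otimes\alpha)^G)$ on representations extends to a distribution $\Theta_\alpha$ on $K$. We also construct a canonical pushforward $\pi_*(\zeta;\psi)\in CH_*(Y)$ of equivariant cycles $\zeta$, which depends on a test function $\psi$ on the Lie algebra of $K$. If a class function $\varphi$ is supported near the conjugacy class of $h\in K$, then
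\begin{equation}\label{eqn.local}
\Theta_\alpha(\varphi)=\frac{1}{|\pi_0(Z)|}\,\pi^h_*\bigl(\tau^{Z^0}(\alpha^{[h]});\,\varphi(h\exp(\cdot))\bigr),
\end{equation}
where $\pi^h$ is the map $X^h\to Y$. Thus each conjugacy class contributes the same cycle as in \eqref{eqn.proper}, and $\tau_Y(\alpha^G)=\Theta_\alpha(1)$ is recovered with a partition of unity. The pushforward commutes with proper maps and extends $\phi$. This does not contradict \cite{EGS}, since a test function is attached to the map $[X/G]\to BG$ and not to the stack alone.

Our third result (Theorem \ref{thm.stacks}) concerns a smooth Artin stack with a good moduli space, with no quotient presentation assumed. We write the Riemann-Roch class of the pushforward of a perfect complex as a sum of terms of the form \eqref{eqn.main}. There is one term for each center of the canonical reduction of stabilizers \cite{Kir2,ER}, and it depends only on the normal bundle of the center and on the restriction of the complex to it.

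Several special cases and analogues were known. For smooth $X$ with a stable point, the class $\tau_Y(\OO_Y)$ can be pushed forward from Kirwan's partial desingularization. That method does not apply to general $\alpha$, because it discards unstable points. Meinrenken and Sjamaar \cite{MS} computed Riemann-Roch numbers of the trivial and prequantum bundles on singular symplectic quotients; the idea of perturbing by a generic coadjoint orbit is taken from their work. Delarue, Ioos and Ramacher \cite{DIR} gave a formula along the strata for circle actions.

The first step of our proof is a formula in $K$-theory (Theorem \ref{thm.ktheory}). It is a version, for coherent sheaves on singular spaces, of Witten's nonabelian localization, as developed by Paradan \cite{Par}, Teleman and Woodward \cite{TW}, and Halpern-Leistner \cite{HL2} for smooth or quasi-smooth spaces. We use Teleman's local cohomology argument \cite{Tel} on an ambient vector bundle, and then cancel the contribution of the ambient space. The indexing of the terms by orthogonal projections of $v$ is modeled on Paradan's decomposition of partition functions; see \cite{SV}. Equation \eqref{eqn.local} is an analogue, in Chow groups and for singular spaces, of the Berline-Vergne formula \cite{BV} for Atiyah's index of a transversally elliptic operator \cite{Ati}, which was extended to families in \cite{Bal}. The analogue of $\pi_*$ in that theory is the infinitesimal index \cite{DPV}.

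We treat only Grothendieck groups, and only over $\C$. The canonical formula \eqref{eqn.local} is proved only for quotient stacks, and we do not consider stacks which are both singular and not quotients.

\subsection{Conventions and notation}
A {\it space} is a separated algebraic space of finite type over $\C$. Grothendieck groups, representation rings $R(H)$ and Chow groups are tensored with $\C$. We index the equivariant Chow groups $CH_m(H,X)$ of \cite{EG1} so that an invariant subvariety $X'$ has dimension $\dim X'-\dim H$. We write $\widehat{CH}(H,X)$ for their product.

Throughout, $G$ is connected and reductive, $T\subset B$ are a maximal torus and a Borel subgroup, and $W$ is the Weyl group. The positive roots are the weights of the nilradical $\n$ of $\bb$. A character $a$ of $T$ has class $e^a\in R(T)$ and value $t^a$ at $t$. We identify its first Chern class with the linear form $a\in\ft^*$. We fix a rational $W$-invariant inner product, and use it to identify rational characters with rational cocharacters.

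\section{Equivariant $K$-theory and fixed loci}

This section recalls the facts we need about Riemann-Roch maps, and sets up localization along the layers.

\subsection{Riemann-Roch maps}
Let a linear algebraic group $H$ act on a space $X$. The map $\tau^H\colon G_0(H,X)\to\widehat{CH}(H,X)$ of \cite[Section 3]{EG2} has the following properties. We write $\tau^H_m$ for its component of dimension $m$.

\smallskip
(R1) It commutes with proper pushforward, and $\tau^H(\E\cdot\alpha)=\ch(\E)\tau^H(\alpha)$ for an equivariant vector bundle $\E$.

(R2) If $H'\subset H$ is closed, then $\tau^{H'}(\alpha|_{H'})=\Td({\mathfrak h}/{\mathfrak h}')\,\tau^H(\alpha)|_{H'}$.

(R3) Its image is dense. In particular, for $\zeta\in CH_m(H,X)$ there is an $\alpha$ such that $\tau^H(\alpha)-\zeta$ has only components of dimension less than $m$.

(R4) If the action is proper, there is an isomorphism $\phi\colon CH_m(H,X)\to CH_m(X/H)$. The group $G_0(H,X)$ is then the direct sum of finitely many of its localizations at maximal ideals of $R(H)$. For $\alpha$ in the summand at the augmentation ideal $\m_1$, we have $\tau_{X/H}(\alpha^H)=\phi(\tau^H\alpha)$.
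\smallskip

For (R4) see \cite[Proposition 3.6]{EG3} and the second step in the proof of \cite[Theorem 6.7]{EG3}; that step does not use smoothness.

Suppose that a central semisimple element $h\in H$ acts trivially on $X$. The {\it twist} of $[\F]$ by $h$ is $[\F](h)=\sum_c c\,[\F_c]$, where $\F_c$ is the subsheaf on which $h$ acts by $c$. Twisting does not change invariants, and it carries the localization at the maximal ideal $\m_h$ to the localization at $\m_1$ \cite[Section 6]{EG3}.

\subsection{Good quotients}
\begin{definition}
A $G$-invariant morphism of spaces $\pi\colon X\to Y$ is {\it admissible} if it is affine and $(\pi_*\OO_X)^G$ is coherent.
\end{definition}

In other words, $X$ has a good quotient which is finite over $Y$. The functor $\F\mapsto(\pi_*\F)^G$ is then exact and preserves coherence, so it defines $\alpha\mapsto\alpha^G\in G_0(Y)$.

This covers every quotient stack with a separated good moduli space $Y$ in the sense of \cite{Alp}. Indeed, such a stack can be written as $[X/\GL_n]$, and $X\to Y$ is affine by Serre's criterion. If $\pi$ is admissible and $h\in T$ has centralizer $Z$, then $X^h\to Y$ is admissible for the identity component $Z^0$, by Luna's finiteness theorem \cite{Lun}.

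Until Section \ref{s.stacks} we fix an admissible $\pi$. We also fix a finite set $\A=-\A$ of characters of $T$. We require it to contain the roots, as well as the weights of some coherent $G$-subsheaf which generates the $\OO_Y$-algebra $\pi_*\OO_X$. Over any affine scheme $Y'$ mapping to $Y$, the pullback of $X$ is then a closed subscheme of $V\times Y'$, for a representation $V$ with weights in $\A$.

\subsection{Layers}
A {\it layer} is a connected component $C$ of $\bigcap_{a\in I}\ker a$, for some possibly empty $I\subset\A$. A {\it flat} is a layer containing $1$. Each layer is a translate of a flat by an element of finite order. For every $x\in X$, the stabilizer $T_x$ is a union of layers, namely its components.

Let $X^C$ be the fixed subspace of the subgroup generated by $C$. Let $B_C$ be the centralizer of $C$ in $B$, with nilradical $\n_C$. Set
$$\Delta_C=\lambda_{-1}((\n/\n_C)^*)=\prod_{a>0,\ a|_C\not\equiv1}(1-e^{-a}),$$
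where the product is over roots. Let $\Sigma_C\subset R(T)$ be the multiplicative set generated by the elements $1-e^a$ with $a\in\A$ and $a|_C\not\equiv 1$. The next lemma is the usual localization theorem for tori, with control of denominators.

\begin{lemma}\label{lem.loc}
(a) The pushforward $i_{C*}\colon G_0(T,X^C)\to G_0(T,X)$ is an isomorphism after inverting $\Sigma_C$.

(b) For a flat $S$, the pushforward $CH_*(T,X^S)\to CH_*(T,X)$ is an isomorphism after inverting the linear forms $a\in\A$ which are nonzero on $\s=\operatorname{Lie}S$.
\end{lemma}

\begin{proof}
Stratify $Y$ by affine schemes, and use coordinates on $V$ which are $T$-eigenvectors. This stratifies $X\setminus X^C$ by finitely many invariant subspaces. On each of them, some eigenfunction of a weight $a\in\A$ with $a|_C\not\equiv1$ is invertible, so $1-e^a$ acts by zero on all equivariant $K$-groups. By the localization sequence, some $d\in\Sigma_C$ kills the kernel and cokernel of $i_{C*}$. This proves (a).

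The same $d$ works for $X\times U$, where $U$ is an open subset of a representation on which $T$ acts freely. Now apply the Riemann-Roch isomorphism for $(X\times U)/T$. Since $\ch(d)$ is a unit times a product of the indicated linear forms, (b) follows.
\end{proof}

For a class $\alpha$ equivariant for $G$, $B$ or $T$, we write
$$\alpha_C=i_{C*}^{-1}(\alpha|_T)\in\Sigma_C^{-1}G_0(T,X^C).$$
We define $\zeta_S$ for an equivariant cycle $\zeta$ in the same way.

\section{Semistable loci}\label{s.semistable}

In this section we attach a proper action to each layer, and describe the stratification which relates these actions to $X$.

\subsection{Generic weights}
Let $v$ be a regular dominant rational weight. For a flat $S$, let $\lambda_S$ be the orthogonal projection of $v$ to $\s$. We assume that $v$ is {\it generic}, meaning that the $\lambda_S$ are pairwise distinct. This excludes finitely many proper subspaces. It implies that
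\begin{equation}\label{eqn.generic}
\langle a,\lambda_S\rangle\neq0\quad\text{for all $a\in\A$ nontrivial on $S$},
\end{equation}
since otherwise the flat $(S\cap\ker a)^0$ would have the same projection as $S$.

Let $G_S$ be the centralizer of $S$. The weight $v-\lambda_S$ is trivial on $S$, and it is regular dominant for $G_S$. Consider the functions on $X^S$, defined \'etale locally on $Y$, which are $B_S$-eigenvectors whose weight is a positive multiple of $v-\lambda_S$. Let $U_S\subset X^S$ be the open subspace where some such function is nonzero. Since $G_S$ is reductive, the formation of $U_S$ commutes with base change on $Y$ and with closed $G$-embeddings. If $C$ is a layer which is a translate of $S$, set $U_C=U_S\cap X^C$.

\begin{lemma}\label{lem.proper}
The group $B_C/S$ acts properly on $U_C$, and the quotient is proper over $Y$. The map $B_S\times_{B_C}U_C\to U_S$ is finite.
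\end{lemma}

\begin{proof}
First let $C=S$. The space $G_S\times_{B_S}U_S$ is the semistable locus of $G_S/B_S\times X^S$ for the ample linearization defined by $v-\lambda_S$. Hence it has a good quotient which is projective over $Y$.

Let $x\in U_S$ have closed orbit. Its stabilizer in $B_S$ is reductive, so its identity component is a torus. After moving $x$ in its orbit, this torus is $T_x^0$, which is a flat $S'\supset S$. A defining eigenfunction is nonzero at $x$, so $v-\lambda_S$ is trivial on $S'$. Thus $\lambda_{S'}=\lambda_S$, and $S'=S$. Closed orbits therefore have finite stabilizer in $G_S/S$. It follows that all semistable points are properly stable, and the action is proper \cite[Corollary 2.5]{MFK}.

For general $C$, let $h\in T/S$ be its image. The centralizer of $h$ in $B_S/S$ is $B_C/S$, and $U_C=U_S^h$. So $B_S\times_{B_C}U_C$ is the part of the global stabilizer of $U_S$ lying over the conjugacy class of $h$. It is finite over $U_S$ \cite[Section 4.1]{EG3}, and the remaining assertions follow from \cite[Lemma 6.4]{EG3}.
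\end{proof}

For a connected solvable group, restriction to a maximal torus is an isomorphism on Grothendieck groups and on Chow groups. We may therefore define
\begin{align*}
\chi_S&\colon G_0(T/S,X^S)\to G_0(B_S/S,U_S)\to G_0(Y),\\
\phi_C&\colon \widehat{CH}(T/S,X^C)\to CH_*(B_C/S,U_C)\to CH_*(Y).
\end{align*}
In each line the first arrow is restriction. The second takes invariants (respectively, applies $\phi$) and pushes forward to $Y$. The map $\phi_C$ lowers dimension by $\dim\n_C$, so it kills all classes of negative dimension.

\subsection{The stratification}
Let $V$ be a representation of $G$ with weights in $\A$, and let $U_S(V)\subset V^S$ be the locus defined above for $V$. When a flat $S$ is understood, subscripts such as ${>}0$ indicate the sum of the weight spaces on which $\lambda_S$ has the given sign. By \eqref{eqn.generic}, $V_0=V^S$. Let $A_S\subset V_{\geq0}$ be the inverse image of $U_S(V)$ under the projection $V_{\geq0}\to V^S$. Let $B_{\geq0}\subset B$ be the connected subgroup with Lie algebra $\bb_{\geq0}$.

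\begin{lemma}\label{lem.strata}
The maps $B\times_{B_{\geq0}}A_S\to V$ are locally closed embeddings, and their images, as $S$ runs over the flats, partition $V$. The images are stable under scalars. They can be ordered so that each is closed in the complement of the preceding ones.
\end{lemma}

\begin{proof}
We use the Kirwan-Ness stratification of $G/B\times V$ for the linearization $v$ (\cite[Sections 12 and 13]{Kir1}, \cite{Nes}; see \cite[Section 2.1]{HL1} for varieties projective over an affine variety). Its strata are indexed by conjugacy classes of pairs $(\lambda,Q)$, where $\lambda$ is a rational cocharacter and $Q$ is a component of its fixed locus. Let $Q^{ss}$ be the semistable locus for the centralizer $G_\lambda$, with the linearization shifted by $-\lambda$. Let $Q^+$ be the locus of points whose limit under $\lambda$ lies in $Q^{ss}$, and let $P_\lambda$ be the parabolic subgroup defined by $\lambda$. The stratum is $G\times_{P_\lambda}Q^+$, and the strata can be ordered as stated.

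Each pair is conjugate to a unique one with $\lambda$ in $\ft$ and $Q=G_\lambda B/B\times V^\lambda$. Let $S$ be the smallest flat with $\lambda\in\s$, so that $G_\lambda=G_S$ and $V^\lambda=V^S$. If $Q^{ss}$ is nonempty, then $V^S$ carries a nonzero eigenfunction whose weight is a positive multiple of $v-\lambda$. Hence $v-\lambda$ is trivial on $S$, which means that $\lambda=\lambda_S$. Conversely, by \eqref{eqn.generic}, $S$ is the smallest flat whose Lie algebra contains $\lambda_S$.

For $\lambda=\lambda_S$ we have $Q^{ss}=G_S\times_{B_S}U_S(V)$ and $Q^+=P_\lambda\times_{B_{\geq0}}A_S$. The stratum is therefore $G\times_{B_{\geq0}}A_S$. Taking the fiber over the base point of $G/B$ gives the partition. Each $U_S(V)$ is stable under scalars, because the spaces of eigenfunctions are graded.
\end{proof}

\section{A localization theorem for invariants}

For $\alpha\in G_0(B,X)$, let $\chi(\alpha)\in G_0(Y)$ be the derived pushforward along $[X/B]\to[X/G]\to Y$. The first map is a $G/B$-bundle. Thus, for $\alpha\in G_0(G,X)$,
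\begin{equation}\label{eqn.flag}
\alpha^G=\chi(\alpha)=\frac1{|W|}\chi(\overline\Delta\,\alpha),\qquad
\overline\Delta=\lambda_{-1}((\g/\bb)^*).
\end{equation}
The second equality is \cite[Proposition 3.10]{EG3}.

Let $S$ be a flat. The group $G_0(T,X^S)$ is graded by the characters $\mu$ of $S$. We complete it by allowing infinite sums which, for every $c$, have only finitely many terms with $\langle\mu,\lambda_S\rangle\geq c$. By \eqref{eqn.generic}, the elements of $\Sigma_S$ act invertibly on the completion, with inverses given by geometric series. Taking the component $\mu=0$ defines the {\it constant term}
$$\CT_S\colon\Sigma_S^{-1}G_0(T,X^S)\to G_0(T/S,X^S).$$

\begin{thm}\label{thm.ktheory}
For every $\alpha\in G_0(B,X)$, the following holds in $G_0(Y)$, the sum being over all flats:
$$\chi(\alpha)=\sum_S\chi_S\bigl(\CT_S(\Delta_S\,\alpha_S)\bigr).$$
\end{thm}

\begin{proof}
{\em Step 1: Embedding in a vector bundle.}
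Let $Y'\to Y$ be proper, and let $p\colon X'=X\times_YY'\to X$ be the projection. Both sides of the formula commute with pushforward along $p$ and $Y'\to Y$. For the right side this holds because $(p_*\alpha)_S=p_*(\alpha_S)$ and because $U_S$ commutes with base change.

Take $Y'$ to be a Chow envelope. Thus $Y'$ is quasi-projective, and each subvariety $Y_1\subset Y$ is the birational image of a subvariety $Y_1'\subset Y'$. Then $p_*$ is surjective. Indeed, given a sheaf on $\pi^{-1}(Y_1)$, pull it back over $Y_1'$ and push it forward again. Its class changes only by a class supported over a proper closed subspace of $Y_1$, and Noetherian induction applies.

We may thus assume that $Y$ is quasi-projective. Then $X$ is a closed $G$-subscheme of a vector bundle $E=V\otimes L$ over $Y$, where $L$ is a line bundle and $V$ is a representation with weights in $\A$. Let $\alpha=[\F]$, and regard $\F$ as a sheaf on $[E/B]$.

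\medskip
{\em Step 2: Local cohomology.}
The strata of Lemma \ref{lem.strata} are stable under scalars, so they induce a stratification of $[E/B]$ by substacks smooth over $Y$. The derived pushforward of $\F$ to $Y$ is an iterated extension of complexes $K_S$, one for each flat. Here $K_S$ is the pushforward of the local cohomology of $\F$ along the stratum of $S$. We will show that $K_S$ has bounded coherent cohomology, and that its class is the term indexed by $S$.

Fix $S$. Write $U\subset E^S$ and $A\subset E_{\geq0}$ for the open subschemes induced by $U_S(V)$ and $A_S$. Then $U\cap X=U_S$. The stratum is a regular embedding
$$j\colon[A/B_{\geq0}]\to[E/B],$$
closed in an open substack. Let $c$ be its codimension. Its normal bundle $N$ fits in an exact sequence of vector bundles on $A$,
\begin{equation}\label{eqn.normal}
0\to\bb/\bb_{\geq0}\to E/E_{\geq0}\to N\to0.
\end{equation}

The local cohomology of the structure sheaf along a regular embedding lies in degree $c$. It has an increasing exhaustive filtration with quotients $j_*(\det N\otimes\Sym^kN)$, $k\geq0$. The local cohomology of $\F$ is obtained from it by taking the derived tensor product with $\F$. Hence $K_S$ is the colimit of a sequence whose successive cones are the pushforwards to $Y$ of
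$$\G_k=Lj^*\F\otimes\det N\otimes\Sym^kN\,[-c].$$
These are bounded complexes with coherent cohomology supported on $A\cap X$.

\medskip
{\em Step 3: Finiteness.}
Let $q\colon A\to U$ be the projection, and let $r\colon[A/B_{\geq0}]\to[U/B_S]$ be the induced map. For a coherent sheaf $\G$ on the source, $Rr_*\G$ is computed by the Chevalley-Eilenberg complex $\Lambda^\bullet\n_{>0}^*\otimes q_*\G$.

The sheaf $q_*\G$ is finitely generated over $\Sym E_{>0}^*$. So its $S$-weight spaces are coherent, and only finitely many nonzero ones have $\lambda_S$-weight above a given bound. Suppose that $\G$ is supported on $X$. Then the weight spaces are supported on $U_S$, because $q(x)$ lies in the closure of the $T$-orbit of $x$. By d\'evissage, $q_*\G$ has a class in the completion of $G_0(T,U_S)$, and
$$[Rr_*\G]=\lambda_{-1}(\n_{>0}^*)\,[q_*\G].$$

By \eqref{eqn.normal}, $N$ is a quotient of a bundle with strictly negative $\lambda_S$-weights. Therefore the largest $\lambda_S$-weight of $Rr_*\G_k$ tends to $-\infty$ with $k$, and $\gamma=\sum_k[Rr_*\G_k]$ converges in the completion. Only the $S$-invariant part of $Rr_*\G_k$ contributes to the pushforward to $Y$. So only finitely many $k$ contribute, and each contribution is bounded and coherent by Lemma \ref{lem.proper}. Thus $[K_S]$ is obtained by applying $\chi_S$ to the constant term of $\gamma$.

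\medskip
{\em Step 4: Cancellation of the ambient space.}
Let $z\colon U\to A$ be the zero section. The Koszul complex gives $\lambda_{-1}(E_{>0}^*)[q_*\G]=[Lz^*\G]$. For the bundle $N_0=z^*N$ we have
$$\lambda_{-1}(N_0^*)\cdot(-1)^c\det N_0\sum_k\Sym^kN_0=1.$$
By \eqref{eqn.normal}, we also have $\lambda_{-1}(N_0^*)\lambda_{-1}(\n_{<0}^*)=\lambda_{-1}(E_{<0}^*)$.

Let $i^!\colon G_0(T,X)\to G_0(T,X^S)$ be derived restriction along $E^S\subset E$. Combining the identities above gives, on $U_S$,
$$\lambda_{-1}(E_{\neq0}^*)\,\gamma=\lambda_{-1}(\n_{>0}^*)\,\lambda_{-1}(\n_{<0}^*)\,i^!\alpha=\Delta_S\,i^!\alpha.$$
The composite $i^!i_{S*}$ is multiplication by $\lambda_{-1}(E_{\neq0}^*)$, so $i^!\alpha=\lambda_{-1}(E_{\neq0}^*)\,\alpha_S$. This factor is a product of terms $1-L^{-1}e^{-a}$ with $\langle a,\lambda_S\rangle\neq0$, and hence acts invertibly on the completion. We conclude that $\gamma=\Delta_S\alpha_S$.
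\end{proof}

\section{Riemann-Roch for good quotients}

\subsection{Statement of the theorem}
Let $C$ be a layer, a translate of the flat $S$. Choose a splitting $T=S\times T'$, and identify $T'$ with $T/S$. Every $t\in C$ acts trivially on $X^C$. For $\beta\in G_0(T,X^C)$ we may therefore set
$$\tau_t(\beta)=\tau^{T'}\bigl(\beta(t)|_{T'}\bigr)\in\widehat{CH}(T',X^C).$$
We define $\ch_t$ of an equivariant vector bundle in the same way; for example, $\ch_t(e^a)=t^a\exp(a|_{\ft'})$. For $d\in\Sigma_C$, put $\tau_t(\beta/d)=\tau_t(\beta)/\ch_t(d)$. In each dimension this is a rational function of $t\in C$, with values in a finite-dimensional vector space.

By \eqref{eqn.generic}, these functions have no poles on
$$C_v=\{t\in C:\ |t^\mu|=\exp\langle\mu,\lambda_S\rangle\ \text{for all characters $\mu$ of $T$}\}.$$
This is a translate of the maximal compact subgroup of $S$. We give it the invariant measure $dt$ of mass $1$.

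\begin{thm}[Riemann-Roch for good quotients]\label{thm.rr}
Let $\pi\colon X\to Y$ be admissible and let $v$ be generic. For every $\alpha\in G_0(B,X)$,
\begin{equation}\label{eqn.rr}
\tau_Y(\chi(\alpha))=\sum_C\phi_C\left(\frac{1}{\Td(\n_C)}\int_{C_v}\tau_t(\Delta_C\,\alpha_C)\,dt\right),
\end{equation}
where the sum is over all layers. In particular, if $\alpha\in G_0(G,X)$, the right side equals $\tau_Y(\alpha^G)$.
\end{thm}

If $X$ is a smooth scheme and $\alpha=[\E]$, the self-intersection formula gives $\lambda_{-1}(N_C^*)\alpha_C=[\E|_{X^C}]$. Also $\tau^{T'}(\OO_{X^C})=\Td(T_{X^C})$. Substituting these in \eqref{eqn.rr} yields \eqref{eqn.main}.

\subsection{Proof of Theorem \ref{thm.rr}}
Fix a flat $S$, and let $\beta\in G_0(T',U_S)$ be the restriction of $\CT_S(\Delta_S\alpha_S)$. By Theorem \ref{thm.ktheory}, it suffices to show that $\tau_Y(\chi_S(\beta))$ is the sum of the terms of \eqref{eqn.rr} indexed by the translates of $S$.

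\medskip
{\em Step 1: Riemann-Roch on $U_S$.}
The torus $T'$ acts properly on $U_S$. By (R4) and the localization theorem \cite[Theorem 3.3]{EG3}, there is a unique decomposition
$$\beta=\sum_{h\in T'}i_{h*}\beta_h,\qquad\beta_h\in G_0(T',U_S^h)_{\m_h}.$$
If $x\in U_S^h$, then $T_x^0=S$ and $h\in T_x$. So $C=hS$ is a layer, and $U_S^h=U_C$. Thus the sum may be taken over the layers which are translates of $S$.

Fix such a layer $C=hS$, and consider the finite map $f\colon B_S\times_{B_C}U_C\to U_S$. Multiplication of root subgroups gives a $T$-equivariant isomorphism $\n_S/\n_C\simeq B_S/B_C$. It identifies the source of $f$ with $(\n_S/\n_C)\times U_C$. Under this identification, the class induced from a $B_C$-equivariant class on $U_C$ is its pullback by the projection. The map $i_h$ is the composite of the zero section with $f$.

By the Koszul resolution of the zero section, $i_{h*}\beta_h$ is therefore the pushforward under $f$ of the class induced from $\Delta'\beta_h$, where
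$$\Delta'=\lambda_{-1}((\n_S/\n_C)^*)=\Delta_C/\Delta_S.$$
So $\chi_S(i_{h*}\beta_h)$ is the pushforward to $Y$ of the $B_C/S$-invariants of $\Delta'\beta_h$. The element $h$ is central in $B_C/S$. Twisting by it preserves invariants and moves the class to the summand at $\m_1$. By (R4) and (R2),
\begin{equation}\label{eqn.sector}
\tau_Y(\chi_S(i_{h*}\beta_h))=\phi_C\left(\frac{\tau^{T'}\bigl((\Delta'\beta_h)(h)\bigr)}{\Td(\n_C)}\right).
\end{equation}

\medskip
{\em Step 2: The constant term as an integral.}
Write $\alpha_C=\delta/(dd')$ with $\delta\in G_0(T,X^C)$ and $d\in\Sigma_S$, where $d'\in R(T')$ is a product of factors $1-e^a$ with $a|_S=1$ and $h^a\neq1$. Let $i$ be the inclusion $X^C\subset X^S$. After multiplying $\delta$ and $d'$ by further such factors, Lemma \ref{lem.loc} gives $i_*\delta/d=d'\alpha_S$ in $\Sigma_S^{-1}G_0(T,X^S)$.

The constant term is defined on $X^C$ as it is on $X^S$. It commutes with $i_*$ and is $R(T')$-linear. Since $d'\notin\m_h$, we obtain on $U_C$
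$$\Delta'\beta_h=\CT_S(\Delta_C\,\delta/d)/d'.$$

Expand $\Delta_C\delta/d=\sum_\mu\delta_\mu$ in the completion, where $\delta_\mu$ has $S$-weight $\mu$. For $s\in S$ we have $\tau_{sh}(\delta_\mu)=s^\mu\tau_h(\delta_\mu)$. The expansion uses geometric series in characters $a$ with $\langle a,\lambda_S\rangle<0$, and these satisfy $|t^a|<1$ on $C_v$. In any fixed degree, $\exp(ka|_{\ft'})$ is a polynomial in $k$. Hence $\sum_\mu\tau_t(\delta_\mu)$ converges uniformly on $C_v$, in each dimension, to $\tau_t(\Delta_C\delta/d)$.

Integration over $C_v$ picks out the term $\mu=0$, and $\ch_t(d')$ is constant on $C$. Therefore, on $U_C$,
$$\tau^{T'}\bigl((\Delta'\beta_h)(h)\bigr)=\int_{C_v}\tau_t(\Delta_C\alpha_C)\,dt.$$
Together with \eqref{eqn.sector}, this proves the theorem. It also shows that each term of \eqref{eqn.rr} is independent of the splitting of $T$. \qed

\begin{example}
Let $G=\SL_2$ act on its nilpotent cone $X$, so that $Y$ is a point. Let $\alpha=\OO_X\otimes\Sym^n\C^2$, and let $c_n(t)=t^n+t^{n-2}+\dots+t^{-n}$. The layers are $\{1\}$, $\{-1\}$ and $T$.

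For the first two, $U_C=X\setminus\n$ is a single $B$-orbit with stabilizer $\pm1$. They contribute $(n+1)/2$ and $(-1)^n(n+1)/2$. The scheme $X^T$ has length $2$, and $\alpha_T=2c_n(t)/((1-t^2)(1-t^{-2}))$. So $T$ contributes the average of $2c_n(t)/(1-t^2)$ over a circle $|t|>1$. This is $-n$ for even $n$ and $0$ for odd $n$.

The total is $1$ for even $n$ and $0$ for odd $n$, in agreement with $\C[X]=\bigoplus_k\Sym^{2k}\C^2$.
\end{example}

\section{The pushforward on equivariant Chow groups}

In this section we restate Theorem \ref{thm.rr} in a form which does not involve $v$.

\subsection{Statement of the theorem}
Let $K\subset G$ be a maximal compact subgroup, with Lie algebra $\kk$. A {\it distribution} on $K$ or $\kk$ will mean a continuous linear map from the $K$-invariant smooth functions of compact support to a finite-dimensional subspace of $CH_*(Y)$. For a function $\psi$ on $\kk$ and $R>0$, put $\psi_R(\xi)=\psi(R\xi)$. A subscript $j$ denotes the component in $CH_j(Y)$.

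Let $h\in K$, let $Z$ be its centralizer in $G$, and let $\iota\colon X^h\to X$ be the inclusion. By \cite[Theorem 3.3]{EG3}, the map $\iota_*\colon G_0(Z^0,X^h)\to G_0(Z^0,X)$ is invertible after localizing at $\m_h$. For $\alpha\in G_0(G,X)$ we set
$$\alpha^{[h]}=\bigl(\lambda_{-1}((\g/\z)^*)\,\iota_*^{-1}(\alpha|_{Z^0})\bigr)(h)\in G_0(Z^0,X^h)_{\m_1}.$$
When $X$ is smooth this is the restriction to $Z^0$ of the class in \eqref{eqn.proper}.

\begin{thm}\label{thm.canonical}
Let $\pi\colon X\to Y$ be admissible.

(a) For $\alpha\in G_0(G,X)$, there is a unique distribution $\Theta_\alpha$ on $K$ whose value on the character of each representation $V$ is $\tau_Y((V\otimes\alpha)^G)$.

(b) There is a unique linear map $\zeta\mapsto\pi_*(\zeta;\cdot)$ from $CH_*(G,X)$ to distributions on $\kk$ with the following two properties. First,
\begin{equation}\label{eqn.homog}
\pi_*(\zeta;\psi_R)_j=R^{m-j}\,\pi_*(\zeta;\psi)_j\qquad\text{for }\zeta\in CH_m(G,X).
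\end{equation}
Second, for each $\alpha$ and all $\psi$ supported sufficiently near $0$,
\begin{equation}\label{eqn.identity}
\Theta_\alpha(\psi\circ\log)=\sum_m\pi_*(\tau^G_m\alpha;\psi).
\end{equation}

(c) Let $\alpha\in G_0(G,X)$ and $h\in K$. Let $\varphi$ be a smooth class function supported sufficiently near the conjugacy class of $h$. On $\kk\cap\z$, let $\psi$ be the function $\varphi(h\exp\xi)$ near $0$, extended by zero. Then
$$\Theta_\alpha(\varphi)=\frac1{|\pi_0(Z)|}\sum_m\pi^h_*\bigl(\tau^{Z^0}_m\alpha^{[h]};\psi\bigr),$$
where $\pi^h_*$ is the map of (b) for the action of $Z^0$ on $X^h$.

The series in (b) and (c) converge in finite-dimensional subspaces of $CH_*(Y)$.
\end{thm}

\subsection{Proof of Theorem \ref{thm.canonical}}
We may assume that $T\cap K$ is a maximal torus of $K$ and contains $h$. Since $\phi_C$ kills classes of negative dimension, we discard such classes in $\widehat{CH}(T',X^C)$ throughout.

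\medskip
{\em Step 1: Proof of (a).}
For a smooth function $\varphi$ on $T\cap K$, let $J_t\varphi$ be the Taylor series at $0$ of the function $\xi'\mapsto\varphi(t\exp\xi')$ on $\ft'\cap\kk$. It acts on $T'$-equivariant Chow groups. If $\varphi$ is the character of $V$, then $J_t\varphi=\ch_t(V)$. Put
$$F^\alpha_C(t)=\tau_t(\Delta_C\overline\Delta\,\alpha_C)/\Td(\n_C).$$
This function takes values in a finite-dimensional space. Its Laurent expansion on $C_v$ is a finite combination of products of geometric series, so the coefficients grow polynomially. Hence $F_C^\alpha(t\exp\epsilon\lambda_S)$ converges to a distribution on $C\cap K$ as $\epsilon\to0^+$. Define
\begin{equation}\label{eqn.theta}
\Theta_\alpha(\varphi)=\frac1{|W|}\sum_C\phi_C\left(\lim_{\epsilon\to0^+}\int_{C\cap K}J_t\varphi\cdot F^\alpha_C(t\exp\epsilon\lambda_S)\,dt\right).
\end{equation}
If $\varphi$ is the character of $V$, each limit equals the integral of $\ch_t(V)F_C^\alpha(t)$ over $C_v$. So $\Theta_\alpha(\varphi)=\tau_Y((V\otimes\alpha)^G)$ by \eqref{eqn.flag} and Theorem \ref{thm.rr}. Characters span a dense subspace of the smooth class functions, which gives uniqueness.

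\medskip
{\em Step 2: Construction of $\pi_*$.}
For a flat $S$, let $e_S\in\Sym\ft^*$ be the product of the weights of $\n/\n_S$ and of $\g/\bb$. We have $CH_*(T,X^S)=\Sym\s^*\otimes CH_*(T',X^S)$. So for $\zeta\in CH_m(G,X)$, we may view $e_S\zeta_S$ as a rational function $f_S^\zeta$ on $\s$ with values in $CH_*(T',X^S)$. Its poles lie on the hyperplanes $a=0$, for $a\in\A$ nonzero on $\s$. Define
\begin{equation}\label{eqn.push}
\pi_*(\zeta;\psi)=\frac1{|W|}\sum_S\phi_S\left(\lim_{\epsilon\to0^+}\int_{\s\cap\kk}J_\xi\psi\cdot f^\zeta_S(\xi+\epsilon\lambda_S)\,d\xi\right).
\end{equation}
Here $J_\xi\psi$ is the Taylor series of $\psi$ at $\xi$ in the directions $\ft'\cap\kk$, and $d\xi$ corresponds to $dt$ under $\exp$. By \eqref{eqn.generic}, the limits are boundary values of holomorphic functions of moderate growth in a wedge. They therefore exist as distributions \cite[Theorem 3.1.15]{Hor}.

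The class $e_S\zeta_S$ has dimension $m+\dim\n_S$. So the part of $f_S^\zeta$ which is homogeneous of degree $k$ in $\xi$ takes values in dimension $m+\dim\n_S+\dim S+k$. Multiply it by the term of order $l$ in $J_\xi\psi$ and apply $\phi_S$. The result has dimension $j=m+\dim S+k-l$. Replacing $\psi$ by $\psi_R$ multiplies its integral by $R^{l-k-\dim S}=R^{m-j}$. This proves \eqref{eqn.homog}.

\medskip
{\em Step 3: The identity element.}
Let $\beta\in G_0(G,X)_{\m_1}$. For a flat $S$, the function $F_S^\beta$ is defined and meromorphic near $1$. We claim that, for $\psi$ of small support, the sum of the terms of \eqref{eqn.theta} indexed by flats, formed with $F_S^\beta$ and $\varphi=\psi\circ\log$, equals $\sum_m\pi_*(\tau_m^G\beta;\psi)$.

We have $G_0(T,X^S)=R(S)\otimes G_0(T',X^S)$. So for $\delta$ in this group, $\tau^T(\delta)$ is the Taylor series at $0$ of the function $\xi\mapsto\tau_{\exp\xi}(\delta)$ on $\s$. It follows that $F_S^\beta(\exp\xi)=g(\xi)/\ell$, where $g$ is holomorphic near $0$ and $\ell$ is a product of linear forms $a\in\A$ which are nonzero on $\s$.

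By (R1), (R2) and the identity $\ch(1-e^{-a})\Td(e^a)=a$,
$$\frac{\tau^T(\Delta_S\overline\Delta\,\beta_S)}{\Td(\n_S)}=e_S\,(\tau^G\beta)_S.$$
So expanding $g$ in its Taylor series, and grouping the terms by dimension, turns $g/\ell$ into $\sum_mf_S^{\tau^G_m\beta}$. The Taylor series of $g$ converges near $0$ with all its derivatives. It may therefore be multiplied term by term with the boundary value of $1/\ell$. This proves the claim.

Layers other than flats do not meet a small neighborhood of $1$, so the claim implies \eqref{eqn.identity}.

To prove uniqueness in (b), let $\zeta\in CH_m(G,X)$ and choose $\alpha$ as in (R3). For large $R$, equations \eqref{eqn.homog} and \eqref{eqn.identity} express $R^{j-m}\Theta_\alpha(\psi_R\circ\log)_j$ as a convergent power series in $1/R$. Thus
\begin{equation}\label{eqn.limit}
\pi_*(\zeta;\psi)_j=\lim_{R\to\infty}R^{j-m}\,\Theta_\alpha(\psi_R\circ\log)_j.
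\end{equation}
In particular, $\pi_*$ does not depend on $T$, $B$, $\A$, $v$, the splittings or the inner product.

\medskip
{\em Step 4: Arbitrary $h$.}
For the action of $Z^0$ on $X^h$, we use the weight $v$ and the set $\A_h=\{a\in\A:h^a=1\}$. The map $S\mapsto C=hS$ is a bijection from the flats of $\A_h$ to the layers of $\A$ through $h$. We have $(X^h)^S=X^C$, and the centralizer of $S$ in $B\cap Z^0$ is $B_C$.

The semistable locus attached to $S$ for $Z^0$ is $U_C$. To see this, let $p\in G_S/B_S\times X^S$ be fixed by $h$ and unstable for $G_S$. Kempf's parabolic subgroup for $p$ contains $h$, and each of its maximal tori contains an optimal destabilizing cocharacter \cite{Kem}. Choosing a maximal torus which contains $h$, we find that $p$ is unstable for the connected centralizer of $h$ in $G_S$. The converse is clear. Hence the map $\phi_S$ for $Z^0$ is the map $\phi_C$ for $G$.

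Next, $\Delta_C\overline\Delta$ is the product of $\lambda_{-1}((\g/\z)^*)$ with the element $\Delta_S\overline\Delta$ formed for $Z^0$. The latter element is unchanged by twisting by $h$. Since $i_{C*}$ factors through $\iota_*$, we obtain
$$F_C^\alpha(hs)=F_S^{\alpha^{[h]}}(s)\qquad\text{for $s\in S$ near $1$},$$
where the right side is formed for $Z^0$. Let $W^0$ be the Weyl group of $Z^0$. By Step 3, a small neighborhood of $h$ in $T\cap K$ contributes
$$\frac{|W^0|}{|W|}\sum_m\pi^h_*\bigl(\tau_m^{Z^0}\alpha^{[h]};\psi\bigr)$$
to \eqref{eqn.theta}.

The conjugacy class of $h$ meets $T$ in the orbit $Wh$. By the uniqueness in (b), conjugation by the normalizer of $T$ in $K$ identifies the contributions of its points. The orbit has $|W|/(|W^0|\,|\pi_0(Z)|)$ elements, and (c) follows. \qed

\begin{remark}
Let $f\colon X'\to X$ be a proper $G$-map covering a proper map $g\colon Y'\to Y$, where $\pi'\colon X'\to Y'$ is admissible. Then $\Theta_{f_*\alpha}=g_*\Theta_\alpha$. So (R1) and \eqref{eqn.limit} give $\pi_*(f_*\zeta;\psi)=g_*\pi'_*(\zeta;\psi)$.

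Suppose instead that $G$ acts properly and $Y=X/G$. For $\alpha$ supported at $\m_1$, (R4) shows that $\Theta_\alpha(\varphi)=\phi(\widehat\varphi\cdot\tau^G\alpha)$, where $\widehat\varphi$ is the Taylor series of $\varphi\circ\exp$. Hence $\pi_*(\zeta;\psi)=\phi(\zeta)$ whenever $\psi=1$ near $0$, and Theorem \ref{thm.canonical} recovers \eqref{eqn.proper}.
\end{remark}

\section{Smooth stacks with good moduli spaces}\label{s.stacks}

Let $\X$ be a smooth Artin stack of finite type with affine diagonal. Let $\pi\colon\X\to Y$ be a good moduli space, with $Y$ separated. In this section we reduce the Riemann-Roch problem for $\pi$ to Theorem \ref{thm.rr}. The degeneration we use is an algebraic counterpart of the symplectic cutting employed in \cite{MS}.

\subsection{Reduction of stabilizers}
Let ${\mathcal R}$ be a finitely generated graded algebra on $\X$ with ${\mathcal R}_0$ coherent. We write $(\Proj{\mathcal R})^{ss}$ for the open substack where some invariant local section of positive degree is nonzero. It has the good moduli space $\Proj\pi_*{\mathcal R}$, which is projective over $Y$. Its formation commutes with passing to quotients of ${\mathcal R}$ \cite[Section 3]{ER}.

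\'Etale locally on $Y$, the stack $\X$ is $[\Spec A/H]$, where $H$ is reductive and fixes a point \cite{AHR}. Let $\ZZ\subset\X$ be the locus where the stabilizer has maximal dimension. In the charts which meet it, $\ZZ$ is given by the fixed locus of $H^0$. Hence $\ZZ$ is smooth and closed, and its normal bundle $N$ has no $H^0$-invariants. Set
$$\X'=(\operatorname{Bl}_{\ZZ}\X)^{ss},\qquad\PP={\mathbb P}(N\oplus\OO)^{ss},\qquad\DD={\mathbb P}(N)^{ss}\subset\PP.$$

A line in a fiber of $N$ which is preserved by $H^0$ carries a nontrivial character, and so is unstable. Thus the smooth stack $\X'$ has stabilizers of smaller maximal dimension, or is empty. Iterating as in \cite{Kir2,ER}, we obtain a finite sequence $\X=\X_0,\X_1,\dots,\X_{n+1}=\emptyset$. We denote the associated stacks by $\ZZ_j$, $\PP_j$ and $\DD_j$. No stability hypothesis is needed here.

\begin{lemma}\label{lem.quotient}
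There is a projective birational map $[P/\GL_r]\to\PP$, where $P$ is a smooth quasi-projective scheme with a good quotient which is proper over $Y$.
\end{lemma}

\begin{proof}
We may work on one component of $\ZZ$ at a time. In the charts of $\ZZ$, the group $H^0$ acts trivially, and this remains true after blowing up. So every point of an iterated blowup of $\ZZ$ is semistable, and the blowup has a good moduli space which is projective over $Y$.

Over a dense open subspace of the moduli space of $\ZZ$, a chart is finite \'etale. Push forward the bundle given by a faithful representation of $H$, and extend the result to a coherent sheaf $\F$ on $\ZZ$. On a dense open substack, the stabilizers act faithfully on $\F$. Now apply Chow's lemma to the moduli space, blow up a Fitting ideal of $\F$, and resolve singularities functorially. We obtain a smooth iterated blowup $\ZZ'\to\ZZ$ with quasi-projective moduli space, on which the pullback of $\F$ modulo torsion is a vector bundle $\F'$.

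The charts of $\ZZ'$ have the form $[Z'/H]$ with $H^0$ acting trivially. So their tangent bundles $T_{Z'}$ define a vector bundle ${\mathcal T}$ on $\ZZ'$. For $z\in Z'$, let $H_1$ be the kernel of the action of the stabilizer $H_z$ on ${\mathcal T}_z$. The group $H_1$ is reductive and fixes the component of $Z'$ through $z$. Its representations on the fibers of $\F'$ along this component are therefore all isomorphic. They are faithful at a general point, and hence at $z$. Thus all stabilizers act faithfully on ${\mathcal T}\oplus\F'$, and $\ZZ'$ is a quotient stack \cite[Lemma 2.12]{EHKV}.

It follows that $\PP\times_{\ZZ}\ZZ'$ is a smooth quotient stack $[P/\GL_r]$. Semistability in a fiber of ${\mathbb P}(N\oplus\OO)$ depends only on the action of $H^0$. So this stack is the semistable locus of the projective bundle over $\ZZ'$. Its good moduli space is quasi-projective and proper over $Y$, and $P$ is affine over it.
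\end{proof}

\subsection{The Riemann-Roch formula}
Choose a map $[P_j/G_j]\to\PP_j$ as in Lemma \ref{lem.quotient} for each $j$. Let $Y_j$ be the good quotient of $P_j$, and let $g_j\colon Y_j\to Y$ be the induced proper map.

\begin{thm}\label{thm.stacks}
Let $\E$ be a perfect complex on $\X$, and let $\E_j\in K_0(G_j,P_j)$ be the class of the pullback of $\E\otimes\OO_{\PP_j}(-\DD_j)$. Then
$$\tau_Y(\pi_*[\E])=\sum_{j=0}^n g_{j*}\,\tau_{Y_j}\bigl(\E_j^{G_j}\bigr),$$
and each class $\tau_{Y_j}(\E_j^{G_j})$ is given by \eqref{eqn.main} for the action of $G_j$ on $P_j$.
\end{thm}

\begin{proof}
Let ${\mathcal M}=(\operatorname{Bl}_{\ZZ\times0}(\X\times{\mathbb A}^1))^{ss}$. It is flat over ${\mathbb A}^1$, and its good moduli space is projective over $Y\times{\mathbb A}^1$. The coordinate $u$ on ${\mathbb A}^1$ is an invariant section of the ideal of the center. So the fiber over $u=1$ is all of $\X$. The fiber ${\mathcal M}_0$ is the union of $\X'$ and $\PP$, which meet transversally along $\DD$. Hence there is an exact sequence
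$$0\to\OO_{\PP}(-\DD)\to\OO_{{\mathcal M}_0}\to\OO_{\X'}\to0.$$

Pull $\E$ back to ${\mathcal M}$ and push it forward to $Y\times{\mathbb A}^1$. The result is a complex with bounded coherent cohomology. The cones of $u$ and of $u-1$ on this complex are the pushforwards of $\E$ from the two fibers. They have the same class in $G_0(Y)$, by homotopy invariance. Writing $\chi_Y$ for derived pushforward to $Y$, we get
$$\chi_Y(\X,\E)=\chi_Y(\X',\E)+\chi_Y(\PP,\E(-\DD)).$$
By induction, $\pi_*[\E]=\sum_j\chi_Y(\PP_j,\E(-\DD_j))$.

The map $[P_j/G_j]\to\PP_j$ is a projective birational map of smooth stacks, so the derived pushforward of its structure sheaf is $\OO_{\PP_j}$. By the projection formula, the $j$-th term equals $g_{j*}(\E_j^{G_j})$. Applying $\tau_Y$ and Theorem \ref{thm.rr} completes the proof.
\end{proof}

\end{document}
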